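\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\calL{\mathcal{L}}
\def\lap{\lessapprox}
\def\gap{\gtrapprox}

\title{Simplex Range Searching Is Faster with Subtraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ weighted points in $\bbR^d$, simplex range searching asks for the total weight inside a query simplex. With linear storage, partition trees answer a query by adding $O(n^{1-1/d})$ stored values. Chazelle proved in 1989 that this is optimal, up to a logarithmic factor, if weights can only be added. Whether his bound also holds in the group model, which allows subtraction, has remained open. We prove that it does not. There is an absolute constant $\epsilon>0$ such that, for every fixed $d\ge2$, every set of $n$ points in $\bbR^d$ and every abelian group of weights, one can store $O(n)$ values so that each query is an integer combination of $O(n^{1-1/(d-\epsilon)})$ of them. The main step is an inverse theorem: a planar point set on which cuttings and partitions cannot be improved consists essentially of a few projective images of evenly spread sets. Such sets are then handled by matrix non-rigidity.
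\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ weighted points in $\bbR^d$, where $d\ge2$ is fixed. In {\em simplex range searching}, we store combinations of the weights so that the total weight in any simplex can be obtained from few stored values. After work of Willard~\cite{Willard}, Chazelle and Welzl~\cite{CW} and others, Matou\v{s}ek~\cite{Mat93} achieved $O(n)$ storage with $O(n^{1-1/d})$ terms per query; see also Chan~\cite{Chan}. With storage $S$, roughly $n/S^{1/d}$ terms suffice.

This trade-off underlies many geometric algorithms. For example, Wang and Xue~\cite{WX} solve the halfplane coverage problem in roughly $n^{4/3}$ time. Every step of their algorithm takes $O(n\log n)$ time, except one that represents halfplanes by canonical subsets. They suggest that the exponent $4/3$ may be inherent, at least in a restricted model.

The main evidence that the trade-off is optimal is Chazelle's lower bound~\cite{Cha89} in the {\em semigroup model}, where only addition is available. Some query then needs $\Omega(n/\sqrt S)$ terms in the plane, and $\Omega(n/(S^{1/d}\log n))$ terms in $\bbR^d$. In most applications, however, weights can also be subtracted. Extending the lower bound to this {\em group model} is a long-standing open problem; see the surveys~\cite{Aga,Mat94}.

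In this paper, we show that the extension is false. For every point set, $O(n)$ stored values and
\[
O\big(n^{1-1/(d-\epsilon)}\big)
\]
terms per query suffice, where $\epsilon>0$ is an absolute constant (Theorem~\ref{thm:main}). The coordinates are arbitrary reals. All coefficients are integers, so the result holds for every abelian group. For halfspaces we improve the whole trade-off (Corollary~\ref{cor:trade}). To our knowledge, no polynomial improvement over partition trees was known, even for halfplanes.

\subsection{Other related work}

Semigroup lower bounds for halfspaces were proved by Br\"onnimann, Chazelle, and Pach~\cite{BCP}. Arya, Mount, and Xia~\cite{AMX} made them nearly tight for integral semigroups. The known lower bounds in the group model concern offline or dynamic problems~\cite{Cha98,Larsen}. Dvir, Golovnev, and Weinstein~\cite{DGW} showed that strong static lower bounds in this model would yield rigid matrices.

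Alman and Williams~\cite{AW} discovered that Hadamard matrices are not rigid. This was extended to Fourier and Toeplitz matrices by Dvir and Liu~\cite{DL}, and to Kronecker products by Alman~\cite{Alman}. Cancellation also drives the recent 3SUM algorithm of Alman and Vassilevska Williams~\cite{AVW}, which we do not use.

\subsection{Our approach}

If the points are spread evenly over a square, we round them to a lattice. A change of coordinates turns all lines into translates of one parabola, so the rounded problem is a convolution. Its matrix is the sum of a low-rank matrix and a sparse one, which gives a polynomial saving.

For a general point set there is no useful scale at which to round. We instead describe several ways of saving a polynomial factor by cuttings alone, and ask what it means for all of them to fail. In turn, we extract two pencils of lines that cut the points evenly, a common length scale, and a small sumset. The slopes of the difficult queries then behave like a ring, and a sum-product argument forces the points to be evenly spread.

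The passage from incidences to sumsets is modeled on Bourgain, Katz, and Tao~\cite{BKT}. The last step adapts the ratio-set argument of Guth, Katz, and Zahl~\cite{GKZ}. Their non-concentration hypothesis is unavailable here, and we replace it by an inequality that follows from the difficulty of the queries (Lemma~\ref{lem:slopes}).

\paragraph{Remark.}
As in Chazelle's lower bound, we count only stored values and terms. Preprocessing is free, and so is deciding which terms and coefficients to use. For a fixed $P$, that information can be read from a polynomial-size index that is independent of the weights. We therefore do not obtain a faster RAM algorithm for halfplane coverage, and the question of~\cite{WX} about its running time stays open. Our $\epsilon$ is very small and we do not estimate it.

\paragraph{Outline.}
Section~\ref{sec:spread} treats well-spread sets, Section~\ref{sec:plane} treats all planar sets, and Section~\ref{sec:high} extends the result to higher dimensions and to simplices.

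\section{Well-spread point sets}\label{sec:spread}

In this section, we obtain a polynomial saving for points that are evenly spread over a square.

\subsection{Preliminaries}

A {\em scheme} of {\em size} $S$ and {\em cost} $Q$ consists of $S$ vectors in $\bbZ^P$, called {\em generators}, such that the indicator vector of each query is an integer combination of at most $Q$ generators and unit vectors. Storing the $n$ weights and the weighted sum given by each generator yields a structure with storage $n+S$ and $Q$ terms per query. Schemes for disjoint point sets can be combined by adding their sizes and costs.

Only finitely many subsets of $P$ are cut out by queries, and all of them survive a small perturbation. We thus assume general position throughout. We also ignore the rounding of large parameters to integers.

For a line $\ell$, let $h_\ell\in\bbZ^P$ indicate the points below $\ell$. Once the all-ones vector is a generator, it suffices to represent the vectors $h_\ell$, and at most $n^2$ lines need to be considered.

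\begin{lemma}[de Berg and Schwarzkopf~\cite{BS}]\label{lem:cut}
Consider $k$ lines, of which $v$ pairs intersect inside a possibly unbounded convex polygon $\Delta$ with $O(1)$ sides. For any $q\ge1$, one can cut $\Delta$ into $O(1+k/q+v/q^2)$ triangles, each crossed by at most $q$ lines.
\end{lemma}

Apply the lemma to the lines dual to $k$ points, and store $h_\ell$ for one line $\ell$ from each triangle. This is a scheme of cost $q+1$ for all lines dual to points of $\Delta$. When $\Delta$ is the whole plane, we call it a {\em $q$-table}. Its size is $O(1+k^2/q^2)$.

\subsection{Decomposing Toeplitz matrices}

Call a matrix {\em $(r,t)$-soft} over a ring if it equals $UV+W$ over that ring, where $U$ has at most $r$ columns and each row of $W$ has at most $t$ nonzero entries. The product of an $(r,t)$-soft and an $(r',t')$-soft matrix is $(r+r',tt')$-soft.

The theorem of Dvir and Liu~\cite{DL} gives rank $N^{1-o(1)}$ over the complex numbers for Toeplitz matrices of order $N$. We need a fixed saving in the exponent and integer entries, so we prove the required form. The use of many distinct primes comes from~\cite{DL}, and the concentration argument from~\cite{AW,Alman}. The next lemma borrows registers as in~\cite{BC}; a factorization of this kind also appears in~\cite{OAI}.

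A {\em matching matrix} adds multiples of some coordinates to other coordinates, in disjoint pairs. A {\em layer} is the product of a matching matrix and a matrix with at most one nonzero entry per row. Let $F_p$ be the Fourier matrix of order $p$.

\begin{lemma}\label{lem:layers}
Let $p$ be prime and $w\in\{2,3\}$. Then $F_p$ is a product of $O(\log^2p)$ layers of order $p$ over $\bbZ[\zeta,1/(wp)]$, for a suitable root of unity $\zeta$.
\end{lemma}
\begin{proof}
Let $z$ be a primitive $p$-th root of unity and $\pi_j=\prod_{l=1}^j(z^l-1)$. For $j<p$, $\pi_j$ divides $p$ and is thus a unit. Newton interpolation at $1,z,z^2,\ldots$ gives
\[
z^{ij}=\pi_i\pi_j\sum_{k=0}^{\min(i,j)}\frac1{\pi_{i-k}}\cdot\frac{z^{k(k-1)/2}}{\pi_k}\cdot\frac1{\pi_{j-k}}.
\]
Hence $F_p$ is a product of diagonal matrices and two unit triangular Toeplitz matrices. In particular, $F_w$ takes $O(1)$ layers. By the fast Fourier transform, $F_{w^j}$ and its inverse take $O(j)$ layers.

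It remains to factor a unit lower triangular Toeplitz matrix of order $u\le p$. This is clear for bounded $u$. Otherwise, split it into halves:
\[
\begin{pmatrix}T_1&0\\ C&T_2\end{pmatrix}=
\begin{pmatrix}T_1&0\\0&T_2\end{pmatrix}
\begin{pmatrix}I&0\\T_2^{-1}C&I\end{pmatrix}.
\]
We treat $T_1$ and $T_2$ recursively in parallel, so it suffices to implement the last factor with $O(\log u)$ layers.

Both $T_2^{-1}$ and $C$ are Toeplitz. Cut their index ranges into $O(1)$ pieces of length at most $h=\lfloor u/100\rfloor$. We must then perform $O(1)$ updates $Y\mathrel{+}=A_1A_2X$, where $X,Y$ are disjoint groups of coordinates and $A_1,A_2$ are Toeplitz with dimensions at most $h$. Write $A_1A_2=J_1C_1J_2C_2J_3$, where the $C_i$ are circulant of order $w^j\in[2h,6h]$ and the $J_i$ are partial permutation matrices.

For a third group $Z$ with arbitrary contents, the sequence
\[
Z\mathrel{+}=A'X,\qquad Y\mathrel{+}=AZ,\qquad Z\mathrel{-}=A'X,\qquad Y\mathrel{-}=AZ
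\]
adds $AA'X$ to $Y$ and restores $Z$. There is room to borrow four groups of size $w^j$. Our update therefore reduces to $O(1)$ updates that each involve a single factor $J_i$ or $C_i$. The former are matching matrices. The latter become matching matrices after applying $F_{w^j}$ to both groups.
\end{proof}

\begin{lemma}\label{lem:toep}
There is a constant $\delta\in(0,1)$ such that every integer Toeplitz matrix $T$ of order $N$ is $(O(N^{1-\delta}),O(N^{1/4}))$-soft over $\bbZ$.
\end{lemma}
\begin{proof}
Fix $w\in\{2,3\}$. Let $B$ be the product of the $k=x^{1-o(1)}$ primes in $(x,2x]$, and work over a ring $R=\bbZ[\zeta,1/(wB)]$ containing the rings of Lemma~\ref{lem:layers}. Up to permutations, $F_B$ is the Kronecker product of the matrices $F_p$. It is therefore a product of $O(\log^2x)$ Kronecker products of layers.

Consider a Kronecker product of $k$ matching matrices. For an index $i=(i_1,\ldots,i_k)$, let $v(i)$ count the components that are targets of their matching. If entry $(i,i')$ is nonzero, then $i'$ arises from $i$ by replacing exactly $v(i)-v(i')$ targets by their partners. By Hoeffding's inequality, $v$ is within $k^{2/3}$ of its mean for all but $2e^{-2k^{1/3}}B$ indices. Put the exceptional rows and columns into the low-rank part. Each remaining row has at most $(k+1)^{2k^{2/3}}$ nonzero entries.

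Multiplying over the layers shows that $F_B$ is $(o(B),B^{o(1)})$-soft. Fix a large $x$ for which $F_B$, and hence $F_B^{-1}$, is $(8^{-20}B,B^{1/20})$-soft.

Expand $F_B^{\otimes j}=(UV+W)^{\otimes j}$ into $2^j$ terms. A term with at least $j/20$ factors $UV$ factors through dimension $(B/8)^j$. Any other term has at most $B^{j/10}$ nonzero entries per row. A convolution matrix on $\bbZ_B^j$ has the form $(F_B^{-1})^{\otimes j}DF_B^{\otimes j}$ with $D$ diagonal, so it is $(2(B/4)^j,\,4^jB^{j/5})$-soft.

Let $b=(B+1)/2$ and $j=\lceil\log_bN\rceil$. Write the indices of $T$ in base $b$. The difference of two digit vectors modulo $B$ determines the difference of the indices, so $T$ is a submatrix of such a convolution matrix. Since $B/4\le b/2$ and $4B^{1/5}\le b^{1/4}$, the claimed bounds hold over $R$.

The ring $R$ is a free module of constant rank over $\bbZ[1/(wB)]$, with a basis containing $1$. Taking the coefficient of $1$ multiplies the inner dimension of $UV$ by a constant and does not enlarge the support of $W$. After clearing denominators, $u_wT$ satisfies the bounds over $\bbZ$, where $u_w$ is a power of $wB$. Do this for $w=2$ and $w=3$ with disjoint sets of primes larger than $3$. Then $u_2$ and $u_3$ are coprime, so $T$ is an integer combination of $u_2T$ and $u_3T$.
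\end{proof}

\subsection{Reducing to Toeplitz matrices}

Until the end of Section~\ref{sec:plane}, $n$ is large, all point sets have at most $n$ points, and
\[
s=n^{\delta/100},\qquad M=\sqrt{n/s}.
\]
All squares are axis-parallel. A set is {\em well-spread} if it lies in a square of some side $\Lambda$ and every square of side $\Lambda/M$ contains at most $s^2$ of its points.

Let $P\subset[0,1]^2$ be well-spread with $\Lambda=1$. By symmetry, it suffices to treat lines $y=ax+b$ with $|a|\le1$ and $|b|\le2$. Put $\rho=1/(Ms^{14})$.

\begin{lemma}\label{lem:round}
There are $O(M^2)$ generators such that, for each line $\ell$, a combination of $O(M)$ generators and unit vectors equals a $0/1$ vector that agrees with $h_\ell$ except on points within vertical distance $O(\rho)$ of $\ell$.
\end{lemma}
\begin{proof}
Let $m=n^{1/5}$ and $w=m\rho$. Divide the $(a,b)$-range into $O(w^{-2})$ squares of side $w$, and consider one with center $(a_0,b_0)$. One generator accounts for all points with $|y-a_0x-b_0|>2w$. For the other points, use the bounded coordinates $y'=(y-a_0x-b_0)/w$, $a'=(a-a_0)/w$, and $b'=(b-b_0)/w$. Give points and lines the {\em positions}
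\[
\big(\lfloor mx\rfloor,\lfloor m(y'-x^2/2)\rfloor\big)
\quad\text{and}\quad
\big(\lfloor ma'\rfloor,\lfloor m(b'+a'^2/2)\rfloor\big).
\]
If $(u,v)$ is the first position minus the second, then
\[
v+u^2/(2m)=m(y'-a'x-b')+O(1)=(y-ax-b)/\rho+O(1).
\]
Thus the test $v+u^2/(2m)\le0$ is correct except within distance $O(\rho)$ of the line.

The matrix of this test depends only on the difference of the positions. Encoding a position $(i,j)$ as $i+30mj$ makes it a submatrix of a Toeplitz matrix of order $O(m^2)$. Apply Lemma~\ref{lem:toep}, and take the rows of $V$, read as vectors on $P$, as generators. Their total number is
\[
O(w^{-2}m^{2-2\delta})=O(M^2s^{28}n^{-2\delta/5})=O(M^2).
\]
The points with a given position lie within $O(\rho)$ of a segment of length $O(1/m)$, so there are $O(s^2M/m)$ of them. A query thus uses $O(m^2)$ generators and $O(m^{1/2}\cdot s^2M/m)$ unit vectors. Both numbers are $O(M)$.
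\end{proof}

Call a line {\em heavy} if more than $M$ points lie within the distance $O(\rho)$ of Lemma~\ref{lem:round}. For any other line, we correct the errors by unit vectors.

\begin{lemma}
The heavy lines have a scheme of size $O(M^2)$ and cost $O(M)$.
\end{lemma}
\begin{proof}
Cut the unit square into $M$ vertical slabs of equal width. The points near a heavy line occupy at least $\Omega(M/s^2)$ slabs. Choose one such point from every second occupied slab. Consecutive chosen points include $\Omega(M/s^2)$ pairs whose horizontal distance is at least $1/M$ and whose distance is $O(s^2/M)$. In total, $P$ has $O(ns^6)=O(M^2s^7)$ pairs of this kind.

Divide the $(a,b)$-range into squares of side $1/M$. The lines passing within $O(\rho)$ of both points of a pair have slopes in an interval of length $O(\rho M)$, and so lie in $O(\rho M^2)$ squares. By double counting, the number of squares containing a heavy line is
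\[
O\big(M^2s^7\cdot\rho M^2\cdot s^2/M\big)=O(M^2/s^5).
\]
The lines of one square agree on all but $O(Ms^2)$ points. Use one generator for the common part and an $M$-table, of size $O(s^4)$, for the rest.
\end{proof}

The two lemmas give the following.

\begin{theorem}\label{thm:spread}
Every well-spread set has a scheme for halfplanes of size $O(M^2)$ and cost $O(M)$.
\end{theorem}

\section{The general planar case}\label{sec:plane}

In this section, we reduce arbitrary planar sets to well-spread ones.

\subsection{Preliminaries}

A point set with a family $\calL$ of lines is {\em $K$-easy} if it has a scheme of size $n/K$ and cost $\sqrt n/K$. Otherwise it is {\em $K$-hard}. If no family is named, we mean all lines. The parameter $n$ does not change when we pass to subsets.

A {\em change of coordinates} is a projective map that sends no point of the convex hull of the set to infinity. It preserves the subsets cut out by halfplanes, and hence hardness.

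We start with $K=n^\kappa$ and replace $K$ by a fixed power of itself a constant number of times. The constant $\kappa>0$ is chosen last, so that every power of $K$ that occurs is at most $s^{1/10}$. In each proof, $L=K^C$ for a sufficiently large constant $C$. We write $f\lap g$ for $f\le K^{O(1)}g$, where the exponent does not depend on $C$.

A scheme is {\em cheap} if its size is $\lap n/L^{1/3}$ and its cost is $\lap\sqrt n/L^{1/3}$. As $C$ is large, a $K^{O(1)}$-hard instance has no cheap scheme.

We build cheap schemes from subsets of $P$ called {\em blocks}. A line $\ell$ {\em uses} a block if the restriction of $h_\ell$ to that block is a term in its representation. A family of $N$ blocks with at most $k$ points each, of which every line uses at most $t$, has {\em load} $Nk^2t^2$.

\begin{lemma}\label{lem:block}
Suppose there are $M^2L^{O(1)}$ fixed vectors and blocks such that each $h_\ell$, $\ell\in\calL$, is a sum of $ML^{O(1)}$ fixed vectors and restrictions of $h_\ell$ to blocks. Suppose the blocks form families of total load $\lap n^2/L$, and each line uses $O(\log n)$ families. Then there is a cheap scheme. The same holds if $t$ and the cost are both averaged over $\calL$.
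\end{lemma}
\begin{proof}
Give each block a $q$-table with $q=\sqrt n/(tL^{1/3})$. A family then contributes $O(N+Nk^2t^2L^{2/3}/n)$ to the size and $t+\sqrt n/L^{1/3}$ to the cost. The terms $M^2L^{O(1)}$ and $ML^{O(1)}$ are negligible because $M^2=n/s$.
\end{proof}

In a grid with $\lap M$ columns and rows, the boxes entirely below a line form one prefix in each column. These prefixes can serve as fixed vectors, so we only need to account for the boxes that a line meets.

The next lemma lets us keep hardness while extracting structure.

\begin{lemma}\label{lem:greedy}
Let $P$ be $K$-hard. Suppose every $2K$-hard subset of $P$ contains a set of at least $n/K'$ points with a certain property. Then $P$ has a $2KK'$-hard subset with that property.
\end{lemma}
\begin{proof}
Remove such sets until the rest is $2K$-easy. At most $K'$ sets are removed. If all were $2KK'$-easy, then $P$ would be $K$-easy.
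\end{proof}

Accordingly, in Lemmas~\ref{lem:grid}--\ref{lem:same} it suffices to find $n/L^{O(1)}$ points with the stated structure. The structural hypotheses of these lemmas pass to subsets.

\subsection{Reducing to grids}

A set is a {\em $K$-grid} if it lies in a rectangle that is divided into at most $KM$ columns and $KM$ rows, of arbitrary widths, with at most $Ks$ points in each box.

\begin{lemma}\label{lem:grid}
A $K$-hard set has a $K^{O(1)}$-hard subset that is a $K^{O(1)}$-grid after a change of coordinates.
\end{lemma}
\begin{proof}
There is a finite family $\calL$ that has no cheap scheme even with respect to average cost. Otherwise we could repeatedly serve half of the remaining lines, and $O(\log n)$ rounds would give a cheap scheme. We have $|\calL|>M^2$, since otherwise all answers could be stored.

\paragraph{Cells and tubes.}
By the partition theorem with disjoint cells~\cite{Chan}, $P$ is covered by $O(M^2)$ interior-disjoint triangles, called {\em cells}, such that each has at most $s$ points and every line crosses $O(M)$ of them.

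Cut the dual plane into $O(M^2)$ triangles, each crossed by $O(M)$ of the lines dual to cell vertices~\cite{Cha93}. Subdivide them vertically into $O(M^2)$ convex regions, called {\em tubes}, each containing at most $|\calL|/M^2$ lines of $\calL$. We identify a tube with the set of lines dual to its points.

Join a cell $\sigma$ and a tube $\tau$ by an edge if some line of $\tau$ crosses $\sigma$. Such a cell is crossed by a fixed line of $\tau$ or has a vertex whose dual line crosses $\tau$. Thus each tube has $O(M)$ edges. One fixed vector per tube accounts for all cells not joined to it.

For independent uniform $\ell,\ell'\in\calL$, let
\[
\alpha_\sigma(\tau,\tau')=M^4\Pr[\ell\in\tau,\ \ell'\in\tau',\ \ell\cap\ell'\text{ is a point of }\sigma].
\]
Since the cells are disjoint, $\sum_\sigma\alpha_\sigma(\tau,\tau')\le1$.

\paragraph{Removing stars.}
Let $D=M/L^2$. While some cell $\sigma$ is joined to a set $T$ of $D$ tubes with
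\[
\sum_{\tau,\tau'\in T}\alpha_\sigma(\tau,\tau')\le D^2/L^3,
\]
remove these $D$ edges. This happens $O(M^2L^2)$ times.

For a removed star, $T$ contains at most $k_0=D|\calL|/M^2$ lines of $\calL$, and at most $k_0^2/L^3$ pairs of them intersect in $\sigma$. Lemma~\ref{lem:cut} cuts $\sigma$ into $O(L^3)$ triangles, each crossed by at most $k_0/L^3$ of these lines. Split the points of each triangle into blocks of size at most $s/L^3$, which gives $O(L^3)$ blocks for the star. A line of $T$ uses a block only if it crosses the block's triangle. Otherwise the block's indicator vector suffices.

Over all stars there are $O(M^2L^5)$ blocks, and a line uses $O(M^2L^2\cdot D/M^2)=O(M)$ of them on average. The load is $O(n^2/L)$, so the removed edges are handled cheaply.

\paragraph{The remaining edges.}
Let $P_\tau$ be the set of $O(Ms)$ points in cells still joined to $\tau$. Let $v_\tau$ count the pairs in $P_\tau$ that span a line of $\tau$. Applying Lemma~\ref{lem:cut} inside each tube with $q=\sqrt n/L^{1/3}$ gives cost $q+1$ and total size
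\[
O\Big(M^2\sqrt s\,L^{1/3}+\frac{L^{2/3}}n\sum_\tau v_\tau\Big).
\]
By the choice of $\calL$, we must have $\sum_\tau v_\tau\ge n^2/L$.

Write $\tau(p,o)$ for the tube containing the line $po$, and $\sigma(p)$ for the cell of $p$. Call $o\in P$ a {\em partner} of $p$ if $\sigma(p)$ is still joined to $\tau(p,o)$. There are at least $n^2/L$ such ordered pairs. The dual lines of $P$ cross tubes $O(nM)$ times in total. After discarding at most $n/(4L)$ points, each remaining dual line crosses $O(LM)$ tubes, and $\Omega(n/L)$ points still have $\Omega(n/L)$ partners each.

Fix such a point $p$. Its partners are distributed over $O(LM)$ tubes, with $O(n/M)$ in each. Hence at least $D$ tubes each contain $\Omega(n/(L^2M))$ partners. No star can be removed, so at least $D^2/(2L^3)$ pairs of these tubes have $\alpha_{\sigma(p)}\ge1/(2L^3)$. Summing over $p$ gives $n^3/L^{O(1)}$ triples $(p,o,o')$ with
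\[
\alpha_{\sigma(p)}\big(\tau(p,o),\tau(p,o')\big)\ge1/(2L^3).
\]

Fix $o\ne o'$ that occur with $n/L^{O(1)}$ points $p$, and keep those on the more populated side of the line $oo'$. Change coordinates so that lines through $o$ become vertical and lines through $o'$ become horizontal. The tubes cut each of the two pencils into $O(LM)$ intervals, which are our columns and rows. A box determines a pair $(\tau,\tau')$. Since $\sum_\sigma\alpha_\sigma(\tau,\tau')\le1$, its points come from at most $2L^3$ cells.
\end{proof}

\subsection{Reducing to unit grids}

A set is a {\em unit $K$-grid on $X\times Y$}, where $X,Y\subset\bbZ$ and $|X|,|Y|\le KM$, if it lies in the boxes $[x,x+1)\times[y,y+1)$ with $(x,y)\in X\times Y$, and each box has at most $Ks$ points.

\begin{lemma}\label{lem:unit}
A $K$-hard $K$-grid has a $K^{O(1)}$-hard subset that is a unit $K^{O(1)}$-grid after scaling the axes.
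\end{lemma}
\begin{proof}
Let $G=L^2$. The given columns and rows have level $0$. Merging consecutive groups of $G$ gives level $1$, and merging again gives level $2$. For a point, let $w_i$ and $h_i$ be the width of its column and the height of its row at level $i$. Call the point {\em active} for $a>0$ if
\begin{equation}\label{eq:active}
aw_i\le h_{i+1}\quad\text{and}\quad h_i\le aw_{i+1}\qquad(i=0,1).
\end{equation}

We claim that some $a$ has more than $n/L$ active points. Suppose not. The inequalities have at most $4n$ threshold values of $a$. Partition $(0,\infty)$ into $O(L)$ classes, each a singleton or an open interval with at most $n/L$ thresholds. Classify lines by the absolute value of their slope.

For each class, all but $2n/L$ points violate one fixed inequality of \eqref{eq:active} throughout the class. Make the exceptional points a block. These blocks have total load $O(n^2/L)$. Assign every other point to an inequality that it violates.

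Consider the points assigned to $aw_i>h_{i+1}$; the other case is symmetric. Group them by their level-$i$ column and level-$(i+1)$ row. This gives $\lap M^2/G^{2i+1}$ blocks of $\lap G^{2i+1}s$ points. Within one such row, a line of the class has horizontal extent smaller than the width of any nonempty block, so it meets at most two of them. It therefore uses $\lap M/G^{i+1}$ blocks, and the load is $\lap n^2/G$. The total over all classes is $\lap n^2/L$, so Lemma~\ref{lem:block} contradicts hardness. This proves the claim.

Scale the $x$-axis so that $a=1$. Label each level-$0$ column by its value $w_1$ and each level-$0$ row by its value $h_1$. Choose $O(L^2)$ cut values such that each of the open intervals they determine contains $\lap M/L^2$ labels. Only $\lap L^2(M/L^2)^2s=n/L^2$ points have both labels in the same open interval. Hence some cut value lies weakly between $w_1$ and $h_1$ for $\Omega(n/L^3)$ active points.

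Scale both axes so that this value is $1$. By \eqref{eq:active}, these points satisfy $w_0,h_0\le1\le w_2,h_2$. The first inequality places them in $\lap M$ unit columns and rows. The second shows that a unit box contains $\lap G^4s$ of them.
\end{proof}

\subsection{Reducing to small sumsets}

We use three standard facts about finite sets of integers~\cite{TV}.
\begin{itemize}
\item {\em Balog--Szemer\'edi--Gowers.} Suppose $|A|,|A^*|\le HM$, and at least $M^2/H$ pairs of $A\times A^*$ have their difference in a set of size $HM$, where $H\ge2$. Then some $A'\subseteq A$ has $|A'|\ge M/H^{O(1)}$ and $|A'+A'|\le H^{O(1)}M$.
\item {\em Pl\"unnecke--Ruzsa.} If $|A+A|\le H|A|$, then any sum of $j$ sets $\pm A$ has size at most $H^j|A|$.
\item {\em Ruzsa covering.} For nonempty $A'$, we have $A\subseteq A'-A'+F$ for some $F$ with $|F|\le|A+A'|/|A'|$.
\end{itemize}

For $S\subset\bbR$, let $N_r(S)$ be the largest size of a subset whose elements are pairwise at least $r$ apart. Up to constant factors, this is the number of intervals of length $\Theta(r)$ needed to cover $S$. If $r\ge1/2$ and $S'$ has diameter $O(r)$, then considering disjoint translates of $S'$ gives
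\begin{equation}\label{eq:trans}
N_1(S+S')=\Omega\big(N_r(S)\,N_1(S')\big).
\end{equation}

In a unit grid, a line $\ell$ with slope in $[-1,1]$ {\em hits} $x\in X$ if $\ell(x)$ is within distance $2$ of $Y$. It meets $O(1)$ boxes in each column that it hits, and none in the other columns. Random sampling gives a set $X_0\subseteq X$ with $|X_0|\lap L$ that contains one of any $M/L$ consecutive hits of each of our at most $n^2$ lines. We call hits in $X_0$ {\em marked}. Note also that if every line uses $O(M/L)$ single boxes as blocks, their load is $\lap n^2/L^2$.

\begin{lemma}\label{lem:sum}
A $K$-hard unit $K$-grid has a $K^{O(1)}$-hard subset that, possibly after exchanging the axes, is a unit $K$-grid with $|Y+Y|\le K^{O(1)}M$.
\end{lemma}
\begin{proof}
Exchange the axes if necessary, so that the lines with slopes in $[-1,1]$ are $O(K)$-hard. The rows with fewer than $Ms/L$ points contain $\lap n/L$ points in total. Make these points one block and delete these rows from $Y$.

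For consecutive marked hits $x<x'$ of a line $\ell$, call $(x,x',\lfloor\ell(x)\rfloor,\lfloor\ell(x')\rfloor)$ a {\em piece} of $\ell$. Select lines one at a time, as long as some line has at least two {\em new} pieces, meaning pieces of no previously selected line.

Suppose this stops with at most $M^2/L^4$ lines. For each of their $\lap M^2/L^3$ pieces, form a block of the $\lap Ms$ points in the slab $[x,x')$ within vertical distance $1$ of the selected line. The points of the slab below the block give a fixed vector. Together these handle the slab for every line with that piece. A line uses $\lap L$ such blocks, so their load is $\lap n^2/L$. Each line is left with its two unbounded slabs and at most one new piece, where it meets $O(M/L)$ boxes. Lemma~\ref{lem:block} now contradicts hardness.

Hence more than $M^2/L^4$ lines are selected. For each, take two of its new pieces. Let $x_1,x_3$ be the ends of the shorter one, with $x_3$ facing the other piece, and let $x_2$ be the far end of the other piece. Then $x_3=(1-t)x_1+tx_2$ with $0<t\le1/2$. The same triple occurs for $\gap M^2/L^7$ selected lines. Their pairs $(\lfloor\ell(x_1)\rfloor,\lfloor\ell(x_3)\rfloor)$ are distinct, and
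\[
\ell(x_3)-(1-t)\ell(x_1)=t\,\ell(x_2).
\]
Thus $\gap M^2/L^7$ pairs $(y_3,y_1)\in Y^2$ have $y_3-\lfloor(1-t)y_1\rfloor$ within $O(1)$ of $tY$. The map $y\mapsto\lfloor(1-t)y\rfloor$ is at most two-to-one. The Balog--Szemer\'edi--Gowers theorem gives $Y'\subseteq Y$ with $|Y'|\ge M/L^{O(1)}$ and $|Y'+Y'|\le L^{O(1)}M$. The rows of $Y'$ contain at least $n/L^{O(1)}$ points.
\end{proof}

\begin{lemma}\label{lem:same}
A $K$-hard unit $K$-grid with $|Y+Y|\le KM$ has a $K^{O(1)}$-hard subset that, after a change of coordinates, is a unit $K^{O(1)}$-grid on $A\times A$ with $|A+A|\le K^{O(1)}M$.
\end{lemma}
\begin{proof}
As before, set aside the columns with fewer than $Ms/L$ points. We claim that some line meets $M/L$ boxes of $X\times Y$ that lie in distinct rows and distinct columns.

Otherwise, the $\lap M$ boxes met by any line are covered by $M/L$ rows and $M/L$ columns. In their order along the line, they split into $O(M/L)$ runs, each consisting of consecutive boxes of one row or column. Split each run into dyadic runs with respect to rank, at most two of each length. The dyadic runs of length $2^j$ form a family with $N\lap M^2/2^j$, $k\lap2^js$, and $t\lap\min(M/L,M/2^j)$. Its load is $\lap n^2/L$, so Lemma~\ref{lem:block} contradicts hardness.

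Let $y=g(x)$ be the line from the claim, let $b$ be its slope, and put $r=\max(1,|b|)$. Keep the at least $n/L^2$ points in the columns of its $M/L$ boxes. Use the coordinates $(g(x)/r,\,y/r)$, and let $A$ be the set of integers within distance $3$ of $Y/r$. The kept points lie in the boxes of $A\times A$, and $|A+A|=O(|Y+Y|)$.

A horizontal band of height $O(r)$ meets only $O(1)$ of the $M/L$ boxes. Hence a new unit column meets $O(1)$ kept columns, and $N_r(Y)=\Omega(M/L)$. By \eqref{eq:trans}, an interval of length $r$ contains $\lap L$ elements of $Y$. Each new unit box therefore has $\lap Ls$ points.
\end{proof}

\subsection{Reducing to well-spread sets}

We first show that a hard family has many slopes at every scale.

\begin{lemma}\label{lem:slopes}
Suppose a unit $K$-grid on $X\times Y$ is $K$-hard for a family of lines with slope set $B\subset[-1,1]$. Then $N_{1/u}(X)\,N_u(B)\gap M$ for all $0<u\le2$.
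\end{lemma}
\begin{proof}
Let $t=N_{1/u}(X)$, and suppose $tN_u(B)\le M/L$. Split $X$ into $O(t)$ groups, each with diameter at most $1/u$ and at most $KM/t$ elements. Choose $O(N_u(B))$ slopes in $B$ such that every slope of $B$ is within $u$ of a chosen one.

For each group and each chosen slope $b$, sort the points in the group's columns by $y-bx$. Cut this list into blocks of $k=K^2Ms/t$ points, and take the prefixes ending at block boundaries as fixed vectors. There are $O(N_u(B)\,tM)=O(M^2/L)$ blocks.

If the slope of $\ell$ is within $u$ of $b$, then $\ell(x)-bx$ varies by $O(1)$ over a group. The points whose value $y-bx$ lies in this range occupy $O(1)$ boxes per column, and hence $O(1)$ consecutive blocks. So $\ell$ uses $O(t)$ blocks. The load is $\lap n^2/L$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ring}
A $K$-hard unit $K$-grid on $A\times A$ with $|A+A|\le KM$ can be partitioned into $K^{O(1)}$ well-spread sets.
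\end{lemma}
\begin{proof}
By symmetry, assume that the lines with slopes in $[-1,1]$ are $O(K)$-hard. Single boxes cheaply handle all lines with fewer than $M/L$ hits or fewer than two marked hits. For every other line, they handle the points outside the slab between its first and last marked hits.

There are $\lap L^2$ such slabs. Hence the points in some slab $[x_1,x_2)$ are $L^3$-hard for a finite family of lines, each of which hits $x_1$, $x_2$, and at least $M/L$ columns in total. Replace $K$ by $L^3$, and let $L$ be a new large power of $K$.

\paragraph{Sums and products of slopes.}
Let $B$ be the slope set of this family, $\lambda=x_2-x_1$, and $E=\lambda B$. Throughout, a number times a set denotes a dilate. We have $E\subseteq A-A+[-4,4]$.

For $b\in B$, let $A_b$ be the set of hits of a line of the family with slope $b$. Then $b(A_b-A_b)\subseteq A-A+[-4,4]$. Since $|A_b|\gap M$, Ruzsa covering shows that $bA$ lies in $\lap1$ translates of $A-A+[-4,4]$. By the Pl\"unnecke--Ruzsa inequality,
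\begin{equation}\label{eq:ring}
N_1(S)\lap M\quad\text{for every sum $S$ of $O(1)$ sets }\pm A,\ \pm E,\ \pm bE\ \ (b\in B).
\end{equation}

Lemma~\ref{lem:slopes}, with $X=A\cap[x_1,x_2)$ and $u=1/\lambda$, gives $N_1(E)\gap M$. For $r\ge1/2$, some interval of length $r$ therefore contains a subset $E'$ of $E$ with $N_1(E')\gap M/N_r(E)$. Applying \eqref{eq:trans} and \eqref{eq:ring} to $A+E'$ gives $N_r(A)\lap N_r(E)$. A second use of Lemma~\ref{lem:slopes} yields
\begin{equation}\label{eq:hom}
N_{1/u}(E)\,N_u(B)\gap M\qquad(0<u\le2).
\end{equation}

Let $\gamma$ be the largest number such that $B$ has a subset $B_0$ of $L$ elements that are pairwise at least $\gamma$ apart. Then $1/\lambda\le\gamma\le1$, and $B$ is covered by $L$ intervals of length $4\gamma$. By \eqref{eq:hom}, $M/L\lap N_{1/\gamma}(E)\le L(1+4\lambda\gamma^2)$. Hence
\[
\eta:=\frac1{\lambda\gamma^2}\lap\frac{L^2}M.
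\]

\paragraph{The ratios are dense.}
Let $U$ be the set of positive differences of elements of $B_0$, and let
\[
\Xi=\{e/u: e\in B-B,\ u\in U\}\cap[-1,2].
\]
We claim that for $\xi=e/u\in\Xi$ and $j\in\{0,1\}$, the number $\xi'=(\xi+j)/2$ is within $\eta/2$ of $\Xi$.

Put $e'=e+ju$ and $S=2uE+e'E$. The set $S$ has diameter $O(u\lambda)$, and $E+S$ is contained in a sum of the kind in \eqref{eq:ring}. By \eqref{eq:trans} and \eqref{eq:hom},
\[
N_1(S)\lap M/N_{u\lambda}(E)=M/N_u(B)\lap N_{1/u}(E).
\]
Choose $E_0\subseteq E$ with $N_{1/u}(E)$ elements that are pairwise at least $1/u$ apart. The $L|E_0|$ numbers $2uz+e'\lambda b$, for $z\in E_0$ and $b\in B_0$, lie in $S$. As $L$ exceeds the hidden factor above, two distinct pairs satisfy
\[
|2u(z-z')+e'\lambda(b-b')|<1.
\]
The separation of $E_0$ forces $b\ne b'$, say $b>b'$. Dividing by $2u\lambda(b-b')$ gives
\[
\Big|\xi'-\frac{(z'-z)/\lambda}{b-b'}\Big|<\frac\eta2 .
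\]
Since $\xi'\in[-1/2,3/2]$, this ratio belongs to $\Xi$. The claim follows.

Let $h$ be the largest distance from a point of $[0,1]$ to $\Xi$. It is finite because $0\in\Xi$. Every point of $[0,1]$ equals $(z+j)/2$ for some $z\in[0,1]$ and $j\in\{0,1\}$. The claim gives $h\le h/2+\eta/2$, so $h\le\eta$.

\paragraph{Returning to the points.}
We now have $N_\eta(\Xi)=\Omega(1/\eta)$. Since $|U|\le L^2$, one denominator $u$ accounts for $\Omega(1/(\eta L^2))$ ratios that are pairwise at least $\eta$ apart. Multiply them by $\Lambda=\lambda u$ to obtain a set $W\subseteq E-E$. It has diameter at most $3\Lambda$, and its elements are at least $\eta\Lambda=u/\gamma^2\ge1$ apart.

By \eqref{eq:ring}, $N_1(A+W)\lap M$. Apply \eqref{eq:trans} with $(S,S')=(A,W)$, and with $(S,S')=(W,A\cap I)$ for an interval $I$ of length $\eta\Lambda$. We get
\[
N_\Lambda(A)\lap M\eta L^2\lap L^4,\qquad |A\cap I|\lap M\eta L^2.
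\]
An interval of length $\Lambda/M+1$ is covered by $2+1/(M\eta)$ such intervals $I$, so it contains $\lap L^4$ elements of $A$. Thus the points lie in $\lap L^8$ squares of side $\Lambda$. Every square of side $\Lambda/M$ contains $\lap L^8s$ points, which is at most $s^2$.
\end{proof}

Suppose that some set of at most $n$ points is $K$-hard, with $K=n^\kappa$. Lemmas~\ref{lem:grid}--\ref{lem:same} and~\ref{lem:ring} give a $K^c$-hard subset that, in suitable coordinates, is a disjoint union of at most $K^c$ well-spread sets. Here $c$ is an absolute constant. By Theorem~\ref{thm:spread}, this subset is $\Omega(\sqrt s/K^c)$-easy, a contradiction when $\kappa$ is small. We have proved the following.

\begin{theorem}\label{thm:plane}
There is a constant $\kappa\in(0,1/2)$ such that every set of $n$ points in the plane has a scheme for halfplanes of size $O(n^{1-\kappa})$ and cost $O(n^{1/2-\kappa})$.
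\end{theorem}

\section{Higher dimensions and simplices}\label{sec:high}

In this section, we derive the general result from Theorem~\ref{thm:plane}. We use the partition theorem~\cite{Mat92}: for $1\le t\le n$, any $n$ points in $\bbR^d$ can be split into $O(t)$ classes of size $O(n/t)$, each enclosed in a simplex, such that every hyperplane crosses $O(t^{1-1/d})$ of the simplices.

\subsection{Halfspaces}

\begin{lemma}\label{lem:half}
For $d\ge2$ and $1\le r\le\sqrt n$, every set of at most $n$ points in $\bbR^d$ has a scheme for halfspaces of size $O(r^{d-2\kappa}\log^{d-2}n)$ and cost $O(n/r)$.
\end{lemma}
\begin{proof}
For $d=2$, partition the points with $t=r^2$ and pick a representative from each class. Apply Theorem~\ref{thm:plane} to the representatives, and replace each representative by its whole class in every vector. There are $O(r^{2-2\kappa})$ generators. Each of the $O(r)$ unit vectors in a query becomes $O(n/r^2)$ unit vectors. The result is correct outside the $O(r)$ crossed classes, which we correct point by point.

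For $d>2$, random sampling gives a nonempty set $Z\subseteq P$ of size $O(r\log n)$ that meets every open slab containing more than $n/r$ points. Translate the query hyperplane until it first meets a point $z\in Z$. This changes the answer on $O(n/r)$ points, which we correct individually.

It remains to handle hyperplanes through a fixed $z$. Project the other points along rays from $z$ onto the two hyperplanes $x_d=z_d\pm1$. This gives two halfspace problems in dimension $d-1$. The size is thus multiplied by $O(r\log n)$, and the lemma follows by induction.
\end{proof}

For $d\ge3$, take $r=n^{1/(d-\kappa)}$. For $d=2$, use Theorem~\ref{thm:plane} directly. In both cases, halfspaces have a scheme of size $O(n)$ and cost $O(n^{1-1/(d-\kappa)})$.

\begin{corollary}\label{cor:trade}
For each $d\ge2$ there is $\epsilon_d>0$ such that, for $n\le S\le n^d$, every set of $n$ points in $\bbR^d$ has a scheme for halfspaces of size $O(S)$ and cost $O((n/S^{1/d})^{1-\epsilon_d})$.
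\end{corollary}
\begin{proof}
Let $b=(n^d/S)^{1/(d-1)}$. Cut the dual space into $O((n/b)^d)$ simplices, each crossed by at most $b$ dual hyperplanes~\cite{Cha93}. For each simplex, use the linear-size scheme on the corresponding points and one generator for all other points. The size is $O(S)$ and the cost is $O(b^{1-1/(d-\kappa)})$, whereas $n/S^{1/d}=b^{1-1/d}$.
\end{proof}

\subsection{Simplices}

In general position, the indicator of a simplex is the sum of the indicators of the vertical prisms below its upper facets, minus those below its lower facets. Each prism consists of the points of a halfspace whose projections lie in a simplex of $\bbR^{d-1}$.

Let $t=n^\gamma$ for a small constant $\gamma>0$. Apply the partition theorem recursively to the projected points, with parameter $t$. This gives a tree of constant depth whose leaves are single points. The projections inside a query simplex form a disjoint union of nodes. At level $i$, this union has $O(t^{1+i(1-1/(d-1))})$ nodes, each with $O(n/t^i)$ points.

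Give every node the linear-size halfspace scheme for its points in $\bbR^d$. The total size is $O(n)$. Since $\kappa<1$, the cost of a prism is
\[
\sum_iO\Big(t^{1+i(1-\frac1{d-1})}\,(n/t^i)^{1-\frac1{d-\kappa}}\Big)=O\Big(n^{\gamma+1-\frac1{d-\kappa}}\Big).
\]
Choosing $\gamma$ small in terms of $d$ and setting $\epsilon=\kappa/2$ gives our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $\epsilon>0$ with the following property. For every fixed $d\ge2$ and every set of $n$ points in $\bbR^d$ with weights in any abelian group, one can store $O(n)$ integer combinations of the weights such that the total weight in any simplex is an integer combination of $O(n^{1-1/(d-\epsilon)})$ stored values. The coefficients do not depend on the weights or on the group.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Aga} P.~K. Agarwal. Simplex range searching and its variants: a review. In {\em A Journey Through Discrete Mathematics}, Springer, 2017.

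\bibitem{Alman} J.~Alman. Kronecker products, low-depth circuits, and matrix rigidity. In {\em STOC}, 2021.

\bibitem{AVW} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem{AW} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In {\em STOC}, 2017.

\bibitem{AMX} S.~Arya, D.~M. Mount, and J.~Xia. Tight lower bounds for halfspace range searching. {\em Discrete Comput. Geom.}, 47, 2012.

\bibitem{BC} M.~Ben-Or and R.~Cleve. Computing algebraic formulas using a constant number of registers. {\em SIAM J. Comput.}, 21, 1992.

\bibitem{BS} M.~de Berg and O.~Schwarzkopf. Cuttings and applications. {\em Int. J. Comput. Geom. Appl.}, 5, 1995.

\bibitem{BKT} J.~Bourgain, N.~Katz, and T.~Tao. A sum-product estimate in finite fields, and applications. {\em Geom. Funct. Anal.}, 14, 2004.

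\bibitem{BCP} H.~Br\"onnimann, B.~Chazelle, and J.~Pach. How hard is half-space range searching? {\em Discrete Comput. Geom.}, 10, 1993.

\bibitem{Chan} T.~M. Chan. Optimal partition trees. {\em Discrete Comput. Geom.}, 47, 2012.

\bibitem{Cha89} B.~Chazelle. Lower bounds on the complexity of polytope range searching. {\em J. Amer. Math. Soc.}, 2, 1989.

\bibitem{Cha93} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. {\em Discrete Comput. Geom.}, 9, 1993.

\bibitem{Cha98} B.~Chazelle. A spectral approach to lower bounds with applications to geometric searching. {\em SIAM J. Comput.}, 27, 1998.

\bibitem{CW} B.~Chazelle and E.~Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. {\em Discrete Comput. Geom.}, 4, 1989.

\bibitem{DGW} Z.~Dvir, A.~Golovnev, and O.~Weinstein. Static data structure lower bounds imply rigidity. In {\em STOC}, 2019.

\bibitem{DL} Z.~Dvir and A.~Liu. Fourier and circulant matrices are not rigid. {\em Theory of Computing}, 16, 2020.

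\bibitem{GKZ} L.~Guth, N.~H. Katz, and J.~Zahl. On the discretized sum-product problem. {\em Int. Math. Res. Not.}, 2021.

\bibitem{Larsen} K.~G. Larsen. On range searching in the group model and combinatorial discrepancy. {\em SIAM J. Comput.}, 43, 2014.

\bibitem{Mat92} J.~Matou\v{s}ek. Efficient partition trees. {\em Discrete Comput. Geom.}, 8, 1992.

\bibitem{Mat93} J.~Matou\v{s}ek. Range searching with efficient hierarchical cuttings. {\em Discrete Comput. Geom.}, 10, 1993.

\bibitem{Mat94} J.~Matou\v{s}ek. Geometric range searching. {\em ACM Comput. Surv.}, 26, 1994.

\bibitem{OAI} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, 2026.

\bibitem{TV} T.~Tao and V.~Vu. {\em Additive Combinatorics}, Chapters 2 and 6. Cambridge University Press, 2006.

\bibitem{WX} H.~Wang and J.~Xue. Algorithms for halfplane coverage and related problems. In {\em SoCG}, 2024. arXiv:2402.16323.

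\bibitem{Willard} D.~E. Willard. Polygon retrieval. {\em SIAM J. Comput.}, 11, 1982.

\end{thebibliography}
\end{document}
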